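\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}\newcommand{\D}{\mathcal D}\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}\newcommand{\K}{\mathcal K}\newcommand{\Og}{\mathcal O}
\newcommand{\fa}{\mathfrak a}\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\epsilon}\newcommand{\pa}{\partial}\newcommand{\ls}{\lesssim}
\newcommand{\om}{\omega}\newcommand{\ga}{\gamma}\newcommand{\ze}{\zeta}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

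\title{Axi-symmetrization near a point vortex immersed in the perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove nonlinear asymptotic stability of the point vortex for the 2D Euler equation under small, compactly supported, Gevrey-2 perturbations whose support may contain the vortex. The theorem of Ionescu and Jia requires the perturbation to vanish on a disc around the vortex. We require only that its Taylor polynomial of degree three at the vortex be radial, and we obtain the same rates of convergence, uniformly up to the vortex. The proof uses a conformal map that removes the strain at the vortex, and an energy that is non-increasing in time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A concentrated vortex in an ideal planar fluid winds the weaker vorticity around it into a spiral. As the spiral tightens, its non-radial part induces less and less velocity, and the flow is expected to become circular. This process, called axi-symmetrization, is the radial form of inviscid damping.

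For a point vortex it was established at the nonlinear level by Ionescu and Jia \cite{IJ}. Their perturbations vanish on a disc around the vortex, and the admissible size depends on the radius of the disc. The purpose of this paper is to remove the disc.

\subsection{Nonlinear asymptotic stability}
Write the vorticity as $\kappa\delta_{P(t)}+\om(t,\cdot-P(t))$, with $\kappa\ne0$ and $P(0)=0$. In the frame of the vortex, the vortex--wave system of Marchioro and Pulvirenti \cite{MP} reads
\begin{equation}\label{VW}
\pa_t\om+U\cdot\nabla\om=0,\qquad U=\frac{\kappa x^\perp}{2\pi|x|^2}+u(t,x)-u(t,0),\qquad P'(t)=u(t,0),
\end{equation}
where $u=\nabla^\perp\psi$ and $\psi=\frac1{2\pi}\log|\cdot|*\om$. By a solution we mean a function $\om$ that is bounded and compactly supported, locally uniformly in time, and constant along the trajectories of $U$. These trajectories do not reach the origin in finite time, because $u$ is log-Lipschitz and the singular field is tangent to circles.

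\begin{theorem}\label{T1}
Let $\kappa\neq0$, $\lambda_0>0$ and $M>1$. Suppose that $\om_0\in C_0^\infty(\R^2)$ is supported in $\{|x|\le M\}$, that its Taylor polynomial of degree three at the origin is radial, and that
\[
\int_{\R^2}e^{\lambda_0\br\xi^{1/2}}|\widehat{\om_0}(\xi)|^2\,d\xi\le\eps^2,\qquad\eps\le\eps(\kappa,\lambda_0,M).
\]
Then \eqref{VW} has a unique global solution with data $\om_0$. There are $P_\infty\in\R^2$ and $c>0$ with
\[
|P(t)-P_\infty|\ls\eps e^{-c\sqrt t},
\]
and $\om(t)$ converges weakly to a continuous radial function that is Gevrey-2 away from the origin.
\end{theorem}

The condition at the origin consists of eight linear conditions on $\om_0$. It leaves $\om_0(0)$ and $\Delta\om_0(0)$ free. It holds for the data of \cite[Theorem 1.1]{IJ}, and it holds automatically if $\om_0$ has $m$-fold rotational symmetry with $m\ge4$.

\subsection{The general inviscid damping problem}
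Nonlinear inviscid damping was first proved by Bedrossian and Masmoudi \cite{BM}, for the Couette flow on $\T\times\R$. It was extended to a channel and to the class Gevrey-2 in \cite{IJc}, and to monotone shear flows in \cite{IJm,MZ}. Deng and Masmoudi \cite{DM} found instabilities in rougher Gevrey classes. For vortices, the linearized theory is developed in \cite{BCV,CZ,IJl}.

In a channel, vorticity that reaches the walls can obstruct uniform regularity \cite{Z}, and the results in \cite{IJc,IJm,MZ} keep the perturbation away from them. He, Iyer and Zhao \cite{HIZ} recently allowed perturbations of the Couette flow that vanish to infinite order at the walls, in Gevrey classes smoother than Gevrey-2. For the point vortex, \cite{IJ} is the closest earlier work, and we know of no earlier nonlinear damping result in which the perturbation reaches the vortex. Even uniqueness is delicate in that situation; see \cite{St,LM,Me}.

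\subsection{Adapted polar coordinates and precise results}
We use the coordinates $(\theta,y)$ given by $x=y^{-1/2}e^{i\theta}$, in which the vortex sits at $y=\infty$. We write $\br g$ for the average of $g$ in $\theta$, and $u_r,u_\theta$ for the polar components of $u$. Let
\[
N_L[g](y):=\sup_{\theta\in\T,\ a\in\mathbb N_0^2}\frac{|\pa^a_{\theta,y}g(\theta,y)|}{L^{|a|}(|a|!)^2},\qquad
\Phi(t,y):=\int_0^t\Big(\frac{\kappa y}{2\pi}+y^{1/2}\br{u_\theta}(\tau,y)\Big)d\tau.
\]

\begin{theorem}\label{T2}
Given $\kappa\ne0$ and $L,M\geq1$, there are $\overline\eps,c,L'>0$ with the following property. Let $\om_0$ be supported in $\{|x|\le M\}$ and satisfy, for some $\eps\le\overline\eps$,
\begin{equation}\label{data}
N_L[\nabla_{\theta,y}\om_0](y)\le\eps y^{-2}\qquad\text{for all }y>0.
\end{equation}

(i) (global existence) The system \eqref{VW} has a unique global solution with data $\om_0$. Every trajectory that starts in $\{0<|x|\le M\}$ satisfies $|y(t)-y(0)|\ls\eps$ for all $t\geq0$.

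(ii) (asymptotic stability) There are $P_\infty\in\R^2$ and a profile $F_\infty$, with $N_{L'}[\nabla F_\infty]\ls\eps y^{-5/4}$, such that
\[
|P(t)-P_\infty|\ls\eps e^{-c\sqrt t},\qquad
N_{L'}\big[\om(t,\theta+\Phi(t,y),y)-F_\infty(\theta,y)\big]\ls\eps\br t^{-1}y^{-5/4}.
\]

(iii) (damping of the velocity) There is a function $\Omega_\infty(y)$ such that
\[
N_{L'}[\pa_t\Phi(t)-\Omega_\infty]\ls\eps\br t^{-2},\qquad\|u_\theta-\br{u_\theta}\|_{L^\infty}\ls\eps\br t^{-1},\qquad\|u_r\|_{L^\infty}\ls\eps\br t^{-2}.
\]
\end{theorem}

\begin{remark}
By (i), a disc around the vortex that is free of vorticity persists. Hence Theorem \ref{T2} recovers the conclusions of \cite[Theorem 1.2]{IJ}, with the same rates. In \cite[Remark 1.4]{IJ} the disc is described as necessary for damping in Gevrey spaces, by analogy with a wall. Theorem \ref{T2} shows that it is not needed when regularity is measured in the variable $y=|x|^{-2}$.
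\end{remark}

\begin{remark}
We do not know whether the eight conditions at the vortex can be dropped. They make the non-radial vorticity $O(y^{-2})$, which lets us work with the weight $y^p$ for some $p>1$. This inequality is used in Lemmas \ref{Lalpha} and \ref{Lgreen}. We also keep the assumption of bounded support.
\end{remark}

\subsection{Main ideas of the proof}
Two ideas come from \cite{BM}: a coordinate system that follows the mean flow, and time-dependent weights that distinguish resonant from non-resonant modes. Their use at the Gevrey-2 endpoint, and in the frame of the vortex, is due to \cite{IJc,IJ}. We need different versions of both, and we prove all the estimates on the weights here.

\subsubsection{The strain at the vortex}
The surrounding fluid creates a harmonic stream function near the origin. Its quadratic and cubic terms move the coordinate $y$ with speeds of order $y$ and $y^{1/2}$, so they are not perturbative as $y\to\infty$. We absorb both terms into the stream function of the vortex by a time-dependent conformal map. The remaining velocity is bounded, and the Laplacian changes only by a factor.

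\subsubsection{Renormalization and weights}
Our radial coordinate follows only the frequencies $|\xi|\ls t^{4\sigma}$ of the mean flow, where $\sigma$ is small. The coordinate functions are then much smoother than the vorticity, and they can be treated as elements of a Banach algebra. The weights are explicit, and each is the exponential of a concave function times a factor of polynomial growth.

\subsubsection{Variable coefficients}
The Biot--Savart kernel is invariant under dilations of $y$, while the weights are invariant under translations. We estimate the kernel on dyadic shells. As in \cite{Jia,IJm}, we use that it is smooth along the diagonal.

\subsection{Organization}
Section \ref{S2} introduces the coordinates, the weights and the main proposition. Section \ref{S3} deduces the theorems. Sections \ref{S4}--\ref{S6} prove the proposition, and Section \ref{S7} verifies the properties of the weights.

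\section{Renormalization, energy functionals, and the main proposition}\label{S2}

After a rescaling, and a reflection if $\kappa<0$, we may assume that $\kappa=2\pi$ and that $\om_0$ vanishes for $|x|>1/4$. We prescribe the data at time $t=1$ and identify $\R^2$ with $\mathbb C$.

We call a solution \emph{regular} if, on every bounded time interval, it equals a constant $c_*$ on a fixed disc around the origin and satisfies $|\pa_x^a\om|\le C^{|a|+1}(|a|!)^{4/3}$. We work with regular solutions and reach general data by approximation. None of our estimates depends on this disc or on this constant $C$.

Fix a Gevrey-$4/3$ function $\chi$ that vanishes on $(-\infty,1/2]$ and equals $1$ on $[1,\infty)$. Put $\chi_l(v):=\chi(2^{-l}v)-\chi(2^{-l-1}v)$. Also fix $p:=5/4$ and $\sigma:=10^{-3}$.

\subsection{The main change of variables}

\subsubsection{The conformal map}
Near the origin $\psi=c_*|x|^2/4+\re\sum_{k\ge0}\alpha_kx^k$, where
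\begin{equation}\label{alpha}
\alpha_k(t)=-\frac1{2\pi k}\,\mathrm{p.v.}\!\int\om\,x^{-k}\,dx\quad(k\ge1),\qquad P'=i\overline{\alpha_1}.
\end{equation}
Define
\[
w:=x\,e^{\alpha_2x^2+\alpha_3x^3},\qquad J:=|dx/dw|^2,\qquad q:=\pa_t\log w|_x=\dot\alpha_2x^2+\dot\alpha_3x^3.
\]
By the implicit function theorem, $x/w$ is a holomorphic function of $(\alpha_2w^2,\alpha_3w^3)$ near $(0,0)$, and it equals $1$ there. For small $\alpha_2,\alpha_3$ the map is conformal on $\{|w|\le2\}$. From now on $(\theta,y)$ are the polar coordinates of $w=y^{-1/2}e^{i\theta}$, and $g_k(y)$ is the $k$-th Fourier coefficient of $g$ in $\theta$.

We have $U=\nabla_x^\perp H$, where
\begin{equation}\label{Psi}
H=\log|w|+\Psi,\qquad\Psi:=\psi-\re\sum_{k=1}^3\alpha_kx^k,\qquad\Delta_w\Psi=y\big(4(y\pa_y)^2+\pa_\theta^2\big)\Psi=J\om.
\end{equation}
By construction, $\Psi-\br\Psi=O(|w|^4)$ at the origin. Let
\begin{equation}\label{Omega}
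h:=2y^2(\Psi-\br\Psi),\qquad\Omega(t,y):=y+\frac y2\int_y^\infty\br{J\om}(t,y')\frac{dy'}{y'^2}.
\end{equation}
The field $X:=\nabla_w^\perp H$ has components $X^\theta=\Omega+2h/y-\pa_yh$ and $X^y=\pa_\theta h$. Fluid particles move according to
\begin{equation}\label{ydot}
\dot\theta=J^{-1}X^\theta+\im q,\qquad\dot y=J^{-1}\pa_\theta h-2y\re q.
\end{equation}
The measure $J\om\,dw=\frac12J\om\,y^{-2}d\theta dy$ is transported by this flow, so
\begin{equation}\label{Omegat}
\pa_t\Omega=\br{J\om\,\dot y}/(2y).
\end{equation}

\subsubsection{The mean flow}
Let $\widetilde\Omega:=y+c_*/2+\chi(y)(\Omega-y-c_*/2)$ for $y\in\R$. Let $\Pi_\le$ be the Fourier projection in $v\in\R$ onto $\{|\xi|\le Kt^{4\sigma}\}$, and let $\Pi_>:=1-\Pi_\le$. The large constant $K$ is fixed in Section \ref{S5}. We define a diffeomorphism $v=V(t,y)$ of $\R$, with inverse $y=Y(t,v)$, by
\begin{equation}\label{V}
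\pa_tV=\dot V(t,V),\qquad V(1,y)=y+c_*/2,\qquad\dot V:=t^{-1}\Pi_\le R,\qquad R:=\widetilde\Omega(t,Y)-v.
\end{equation}
Since $\Pi_\le$ is smoothing, this is a locally Lipschitz ODE for $V-y-c_*/2$ in a small ball of $H^2(\R)$. If $\Pi_\le$ were the identity, it would give the coordinate of \cite{BM}.

Set $z:=\theta-tv$, so that $\pa_\theta=\pa_z$ and $\pa_y=V_y(\pa_v-t\pa_z)$. Let $F(t,z,v)$ be the vorticity in these coordinates. Let $\om^\flat(v)$ be the average of $\om_0$ over the circle $|x|=v^{-1/2}$, extended by zero to $v\le0$. Our unknowns are $R$ and
\[
f:=v^p(F-\om^\flat),\qquad b:=Y-v+c_*/2.
\]
Suppose that $F$ and $\om^\flat$ are supported in $\{v\ge8\}$, and put $I:=[2,\infty)$. From \eqref{ydot}--\eqref{V} we obtain
\begin{align}
&\pa_tF+\mathbf u\cdot\nabla F+\dot V\pa_vF=0,\label{Feq}\\
&\pa_tf+\mathbf u\cdot\nabla f+\dot V\pa_vf=(u^v+\dot V)S,\qquad S:=pf/v-v^p\pa_v\om^\flat,\label{feq}\\
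&\pa_tR+\dot V\pa_vR=-t^{-1}\Pi_\le R+\br{J\om\,\dot y}/(2y),\label{Req}\\
&\pa_tb+\dot V\pa_vb=-\dot V,\qquad b(1)=0.\label{beq}
\end{align}
Here $\nabla=(\pa_z,\pa_v)$ and $\mathbf u=(u^z,u^v)$. On $\T\times I$ we have $\Omega=v+R$, $u^v=V_y\dot y$ and $u^z=\dot\theta-\Omega+\Pi_>R-tu^v$. That is,
\begin{equation}\label{uz}
u^z=\Pi_>R+(J^{-1}-1)(v+R)+J^{-1}u_0+\im q+2tV_y\,y\re q,\qquad u_0:=2h/y-V_y\pa_vh.
\end{equation}
The values of $\mathbf u$ outside $\T\times I$ do not affect the equations. Estimates on $J,h,\dot y,\mathbf u$ and similar fields refer to extensions from $\T\times I$ to $\T\times\R$, with one extension satisfying all the bounds stated. Extensions of real fields are taken real.

\subsection{Weights, energy functionals, and the bootstrap proposition}
Let $\ze=(k,\xi)\in\Z\times\R$ be dual to $(z,v)$, and let $\br\ze:=1+|\ze|$. We fix $\lambda\in(0,1)$, and then $\delta\le1/2$ with $3C_1\sqrt\delta\le\lambda$. Here $C_1$ is an absolute constant, chosen in Section \ref{S7}. Implicit constants, and small constants $c>0$, may depend on $\lambda,\delta,K$. Let
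\[
\Lambda(\ze):=\lambda(1+t^{-\sigma})\br\ze^{1/2}+C_1\delta\int_t^\infty\min\Big\{1,\frac{\br\ze}{\delta\tau^2}\Big\}^{3/4}d\tau.
\]
For $\ell\in\Z\setminus\{0\}$ define
\[
d_\ell:=2\big(\ell^2/\delta^2+(\xi-\ell t)^2\big)^{1/2},\qquad\tau_\ell:=\delta(t-\xi/\ell),\qquad Z_\ell:=\{\xi:d_\ell<t\}.
\]
The resonant sets $Z_\ell$ are disjoint. With $\varphi:=(1-|k|/t)_+$, put
\[
\fs:=-\varphi\sum_\ell(1-d_\ell/t)_+\arsinh\tau_\ell,\qquad m:=\max\{1,t/d_k\}\ \ (k\ne0),\qquad m:=1\ \ (k=0).
\]
The main weights are
\[
B:=e^{\Lambda+3\fs},\qquad A:=Bm.
\]
We also use
\begin{gather*}
\ga:=\frac{\br\ze^{1/2}}{t^{1+\sigma}}+\min\Big\{1,\frac{\br\ze}{t^2}\Big\}^{3/4}+\Gamma,\qquad\Gamma:=\varphi\sum_\ell\mathbf 1_{Z_\ell}\frac{|\ell|}{d_\ell},\qquad D:=1+|k|+|\xi-kt|,\\
\mu:=t^{1-\sigma}\min\{t,\br\ze\}^\sigma,\qquad\nu:=\mu\max\{1,t^{2\sigma}\br\ze^{-1/2}\}.
\end{gather*}
All these functions are even in $\ze$. We call $Q>0$ \emph{tempered of order $n$} if $Q(\ze)\ls Q(\ze')\br{\ze-\ze'}^n$ uniformly in $t$. We call it \emph{$\xi$-tempered} if this holds when $k=k'$.

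\begin{lemma}\label{Lw}
(a) We have $\lambda\br\ze^{1/2}\le\Lambda\le3\lambda\br\ze^{1/2}$. The function $\Lambda$ is increasing and concave in $\br\ze$, and
\[
\Lambda(\ze_1+\ze_2)\le\Lambda(\ze_1)+\Lambda(\ze_2)-\tfrac\lambda2\br{\ze_2}^{1/2}\qquad\text{if }|\ze_2|\le|\ze_1|.
\]

(b) We have $-\pa_t\log A\gtrsim\ga$ and $-\pa_t\log B\gtrsim\ga$, with constants independent of $K$.

(c) The function $e^{3\fs}$ is tempered of order $12$, and $\ga,\mu,\nu$ are tempered of order $2$. The functions $m$ and $D$ are $\xi$-tempered of order $1$.

(d) We have
\[
t^{-1-\sigma}\le\ga\ls t^{-1-\sigma}\br\ze^2,\qquad m\ls\mu\le t,\qquad\mu\ls t^2\ga,\qquad m\ls\ga\nu,\qquad\nu\le t^{1+\sigma}.
\]
If $m>1$, then $\br\ze m\ls t^2\ga$. If $k\ne0$, then
\begin{equation}\label{key}
t\ls mD,\qquad t\ls\br\ze D,\qquad\br\ze\ls tD,\qquad\br\ze+|k|\mu\ls\ga mD^2.
\end{equation}
At $\ze=(k,kt)$ with $1\le|k|\le4$, we have $\fs=0$, $\ga\approx1$ and $m\approx t$.

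(e) With $Q_A:=e^{3\fs}m$,
\[
\br\ze\big(|\pa_\xi\fs|+|\pa_\xi\log m|\big)\ls t\ga,\qquad\br\ze\Big|\frac{Q_A(\ze)}{Q_A(\ze')}-1\Big|\ls t^2\ga(\ze)\br{\ze-\ze'}^{15}.
\]
\end{lemma}

The lemma is proved in Section \ref{S7}. For a weight $W$ we define
\[
\|g\|_W:=\|W\widehat g\|_{L^2(\Z\times\R)},\qquad|g|_W:=\inf_{g=g_1+g_2}\Big\{\|g_1\|_W+\int W\,d|\widehat{g_2}|\Big\}.
\]
The second norm allows $\widehat g$ to be a measure. This is needed because the velocity does not decay as $v\to\infty$. We also use the weaker norm
\[
[g]:=\int W_0\,d|\widehat g|,\qquad W_0:=e^{\Lambda-\frac\lambda4\br\ze^{1/2}}.
\]
It satisfies $[g_1g_2]\ls[g_1][g_2]$, and $[g]\ls|g|_{B\br\ze^{-n}}$ for every fixed $n$. For functions $a(v)$ we put
\[
\|a\|_\A:=\int e^\Lambda\br\xi^{20}\,d|\widehat a|,\qquad\|a\|_*:=\|a\|_\A+\|a\|_{e^\Lambda\br\xi^{20}}.
\]
By Lemma \ref{Lw}(a), $\A$ is a unital Banach algebra with a translation invariant norm, and $\|a_1a_2\|_*\ls\|a_1\|_\A\|a_2\|_*$.

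Our functionals are, for $j\in\{0,1\}$,
\begin{gather*}
\E:=\|f\|_A^2+\|R\|_{B\mu}^2,\qquad\fa:=\sum_{k=1}^3A(k,kt)|\alpha_k|+\sum_{k=2}^3A(k,kt)|\dot\alpha_k|,\\
\D_j:=\|f\|_{\ga^{j/2}A}+\|R\|_{\ga^{j/2}B\mu}+\fa.
\end{gather*}

\begin{proposition}\label{Pmain}
There is $\eps_1>0$ with the following property. Consider a regular solution for which the coordinates above are defined on $[1,T]$, with $F$ and $\om^\flat$ supported in $\{v\ge8\}$. Assume that on $[1,T]$
\begin{gather}
|c_*|+\|v^p\pa_v\om^\flat\|_*+\|\chi v^{p-1}(\om^\flat-c_*)\|_*+\|\om^\flat/v\|_*\le\eps_1,\label{flat}\\
\D_0+\|b\|_{B\br\xi^{40}}\le\eps_1.\label{boot}
\end{gather}
Then $\E$ is non-increasing on $[1,T]$, and
\begin{equation}\label{concl}
\D_0+\|b\|_{B\br\xi^{40}}+t^2\big([h]+[\mathbf u]+[\dot y]\big)+t^4[\Pi_>R]\ls\E(1)^{1/2}.
\end{equation}
\end{proposition}

We end the section with the product rules. A weight $W=e^\Lambda Q$ is \emph{admissible} if $Q$ is $\xi$-tempered of order $20$. It is \emph{fully admissible} if $Q$ is tempered of order $20$.

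\begin{lemma}\label{Lprod}
(i) If $W$ is admissible and $a=a(v)$, then
\begin{gather*}
\|ag\|_W\ls\|a\|_\A\|g\|_W,\qquad|ag|_W\ls\|a\|_\A|g|_W,\qquad\|ag\|_W\ls\|a\|_*|g|_W,\\
W(k,kt)\,|\widehat{ag}(k,kt)|\ls\|a\|_*\|g\|_W.
\end{gather*}

(ii) If $W$ is fully admissible, then
\[
|g_1g_2|_W\ls|g_1|_W[g_2]+[g_1]|g_2|_W,\qquad\|g_1g_2\|_W\ls|g_1|_W\|g_2\|_B+[g_1]\|g_2\|_W.
\]

(iii) We have $\|g_1g_2\|_{\ga^{j/2}A}\ls|g_1|_{\ga^{j/2}B\mu}\|g_2\|_B+t[g_1]\|g_2\|_{\ga^{j/2}A}$. The factor $t$ may be omitted if $g_1=g_1(v)$.
\end{lemma}

\begin{proof}
Part (i) follows from $W(k,\xi)\ls W(k,\xi')e^{\Lambda(\xi-\xi')}\br{\xi-\xi'}^{20}$ and the inequalities of Young and Cauchy--Schwarz. For fully admissible $W$, Lemma \ref{Lw}(a) gives, for every fixed $n$,
\begin{equation}\label{para}
W(\ze_1+\ze_2)\ls W(\ze_1)W_0(\ze_2)\br{\ze_2}^{-n}\qquad\text{if }|\ze_2|\le|\ze_1|.
\end{equation}
Part (ii) follows by splitting the convolution according to which frequency is larger. For (iii), use $A\ls B\mu$ when $g_1$ has the larger frequency, and $B\le A\le tB$ otherwise. If $g_1=g_1(v)$, use in the second case that $m$ is $\xi$-tempered.
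\end{proof}

\section{Proofs of the main theorems}\label{S3}

\subsection{Gevrey spaces}
In this section $g=\Og(a)$ means that $N_{L'}[g]\ls a$, in the variables indicated, for some $L'$ independent of $t$ and of the solution. Such bounds are stable under products and under composition with maps whose gradient is $\Og(1)$. They are also stable under inversion of one-dimensional maps with derivative bounded below. See \cite[Lemmas 3.1 and 3.2]{IJ}.

We have $g=\Og([g])$. Conversely, if $g=\Og(\eps v^{-3/4})$ is supported in $\{v\ge1/2\}$, then $\|e^{c|\ze|^{1/2}}\widehat g\|_{L^2}\ls\eps$ for some $c=c(L')>0$. Finally, suppose that $\phi$ is real and $\nabla\phi=\Og(t)$. Fa\`a di Bruno's formula gives $|\pa^ne^{i\phi}|\le C^n(n!)^2\sum_{l\le n}t^l/(l!)^2$. Enlarging $L'$, we get
\begin{equation}\label{phase}
e^{i\phi}=\Og(e^{c\sqrt t})\qquad\text{for every fixed }c>0.
\end{equation}

\subsection{Regular solutions}
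The next lemma is a version of the classical persistence of Gevrey regularity; compare \cite{KV}.

\begin{lemma}\label{Lreg}
Compactly supported Gevrey-$4/3$ data that are constant near the origin generate a global regular solution.
\end{lemma}

\begin{proof}
A global solution exists by \cite{MP}. Its trajectories satisfy $|\frac d{dt}|x||\ls|x|(1+|\log|x||)$, so $\om$ is constant on a fixed disc for $t\le T$. Inside this disc we may replace the vortex field by a Gevrey-$4/3$ field. Smoothness then propagates as for the Euler equation.

Let $a_n:=n^2(n!)^{-4/3}\max_{|a|=n}\|\pa^a\om\|_{C^{1/2}}$. Differentiate the equation and use Schauder estimates together with $\binom n{l+1}\binom nl^{-4/3}\le n$. For $n\ge2$ this gives
\[
a_n(t)\le a_n(1)+Cn\int_1^t\Big(a_n+\sum_{l=1}^{n-1}\frac{n^2}{l^2(n-l)^2}(a_l+C^l)a_{n-l}\Big)d\tau.
\]
Take $a\ge C+\sup_{t\le T}a_1$, and then $C'$ sufficiently large. By induction, $a_n(t)\le a\,(C'e^{C't})^{n-1}$.
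\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T2}]
{\bf Step 1. The initial data.} By \eqref{data}, $\om_0$ has a limit $c_*=O(\eps)$ at the origin. In the polar coordinates of $x$, replace $\om_0$ by
\[
c_*+\big(1-\chi(2^{-n}y)\big)(\varrho_n*\om_0-c_*),
\]
where $\varrho_n$ is a Gevrey-$4/3$ mollifier at scale $2^{-n}$ and $n$ is large. These data converge uniformly to $\om_0$ and vanish for $y\le15$. They satisfy \eqref{data} with $C\eps$ and $CL$, uniformly in $n$, because $\om_0-c_*=\Og(\eps/y)$. Until Step 5 we consider the regular solution with such data.

At $t=1$, \eqref{alpha} gives $|\alpha_k|\ls\eps$ for $k\le3$. Since $|U\cdot\nabla\om_0|\ls\eps|x|^{3/2}$, we also have $|\dot\alpha_k|\ls\eps$. The polar coordinates of $x$ and $w$ differ by $\Og(\eps)$. Hence, at $t=1$,
\[
F-\om^\flat=\Og(\eps v^{-2}),\qquad\pa_v\om^\flat=\Og(\eps v^{-2}),\qquad R=\Og(\eps/v),
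\]
and $R$ vanishes for $v\le1/4$. Choose $\lambda$ small, depending on $L$. Then $\D_0(1)\ls\eps$, and the left side of \eqref{flat} is $O(\eps)$ for all $t$.

{\bf Step 2. The continuity argument.} For a regular solution, $f$ is compactly supported. The function $b$ is transported by a band-limited field in $L^2$, so $\widehat b$ decays exponentially in $L^2$. Thus $f$ and $R$ lie in an $L^2$-based Gevrey-$4/3$ class. All our norms are therefore finite and continuous in time, and the energy identities below are justified.

As long as the hypotheses of Proposition \ref{Pmain} hold, the left side of \eqref{boot} is $O(\eps)$ and $|\dot y|\ls\eps t^{-2}$. In particular $F$ is supported in $\{v\ge14\}$. If $\eps\ll\eps_1$, the hypotheses therefore hold for all time. On $\T\times I$ we obtain
\begin{equation}\label{out}
\begin{gathered}
\nabla F=\Og(\eps v^{-5/4}),\qquad b=\Og(\eps),\qquad h,\ \mathbf u,\ \dot y=\Og(\eps t^{-2}),\qquad\Pi_>R=\Og(\eps t^{-4}),\\
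|\alpha_1|+|\alpha_2|+|\alpha_3|+|\dot\alpha_2|+|\dot\alpha_3|\ls\eps e^{-\lambda\sqrt t}.
\end{gathered}
\end{equation}
This gives the bound on trajectories in (i). By \eqref{alpha} it also gives the convergence of $P$.

{\bf Step 3. The profile.} For $y\ge4$, let $\widetilde F(t,z,y)$ be the vorticity at the point $x=y^{-1/2}e^{i(z+tV(t,y))}$. By \eqref{phase} and \eqref{out}, the polar coordinates of $w(x)$ differ from those of $x$ by $\Og(\eps e^{-c\sqrt t})$, as functions of $(z,y)$. The same bound holds for $J-1$ and $q$. Therefore
\begin{equation}\label{Ftilde}
\widetilde F(t,z,y)-F(t,z,V(t,y))=\Og(\eps e^{-c\sqrt t}y^{-5/4}).
\end{equation}
The function $\pa_t\Phi$ is given by the formula \eqref{Omega} for $\Omega$, with $\br{\widetilde F}$ in place of $\br{J\om}$. Substituting $y'=y+s$, we get
\begin{equation}\label{PhiOm}
\pa_t\Phi-\Omega=\Og(\eps e^{-c\sqrt t}).
\end{equation}
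By \eqref{V}, $\pa_t(tV)=\Omega-(\Pi_>R)(V)$. Hence $\pa_t(\Phi-tV)=\Og(\eps t^{-4})$ and $\pa_y(\Phi-tV)=\Og(1)$. Equation \eqref{Feq} now gives
\[
\frac d{dt}F(t,\theta+\Phi-tV,V)=\big(\pa_t(\Phi-tV)-u^z\big)\pa_zF-u^v\pa_vF=\Og(\eps t^{-2}y^{-5/4}).
\]
Integrating in time and using \eqref{Ftilde}, we obtain (ii).

{\bf Step 4. The velocity.} By \eqref{ydot} and \eqref{Omegat},
\[
\pa_t\Omega=\br{J\om\,\pa_\theta h}/(2y)+\Og(\eps e^{-c\sqrt t}).
\]
Substitute $J\om=\Delta_w\Psi$ and integrate by parts in $\theta$. This gives
\[
\br{J\om\,\pa_\theta h}/(2y)=y^3\pa_y\big(y^{-3}\br{\pa_yh\,\pa_\theta h}\big)=\Og(\eps^2t^{-3}).
\]
With \eqref{PhiOm}, this proves the first bound in (iii) for $y\ge4$. For $y\le4$ the function $\pa_t\Phi$ is independent of $t$.

For $y\ge3$, the radial component of $\nabla_w^\perp\Psi$ is $-\frac12y^{-3/2}\pa_\theta h=O(\eps t^{-2})$. Its angular component differs from its average by $y^{-1/2}(2h/y-\pa_yh)=O(\eps t^{-1})$, and this average is Lipschitz in $|w|$. Passing from $(w,\Psi)$ to $(x,\psi)$ produces errors of size $O(\eps e^{-c\sqrt t})$. This proves the remaining bounds for $|x|\le1/2$.

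Outside the disc $\{|x|\le1/3\}$, the function $\psi-\br\psi$ is bounded and harmonic. It is $O(\eps t^{-2})$ on the circle $|x|=2/5$. Hence its gradient is $O(\eps t^{-2})$ for $|x|\ge1/2$.

{\bf Step 5. The limit, and uniqueness.} All these bounds are uniform in $n$. Along a subsequence, the solutions and the profiles converge with all derivatives, locally uniformly away from the origin, and the velocities converge uniformly. The limit $\om$ is a solution with data $\om_0$ that satisfies (i)--(iii). By (ii), $|\nabla_x\om|\ls t|x|^{-1/2}$.

Let $\om'$ be another solution with the same data, and let $U'$ be its velocity. On bounded time intervals, $|U-U'|\ls|x|^{1/2}\|\om-\om'\|_{L^\infty}$. Along a trajectory of $U'$ we therefore have
\[
\Big|\frac d{dt}(\om-\om')\Big|=|(U'-U)\cdot\nabla\om|\ls\|\om-\om'\|_{L^\infty}.
\]
Gronwall's inequality gives $\om=\om'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
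By Taylor's formula, $\om_0=c_*+c'|x|^2+\sum_{|a|=4}x^ag_a(x)$. Here $|c_*|+|c'|\ls\eps$, and the $g_a$ are Gevrey-2 functions of size $O(\eps)$. The map $(\theta,y)\mapsto y^{-1/2}e^{i\theta}$ is analytic and bounded in a complex neighborhood of $\T\times[(2M)^{-2},\infty)$ of fixed width. Thus \eqref{data} holds with $C\eps$, and Theorem \ref{T2} applies.

By (iii), $u$ converges uniformly to a circular field. So $\om(t)$ converges weakly to a radial function, and by (ii) this function is $\br{F_\infty}$.
\end{proof}

\section{Bounds on the functions $Y$, $\dot V$, $J$, $\mathbf u$, and $\alpha_k$}\label{S4}

In Sections \ref{S4}--\ref{S6} we assume the hypotheses of Proposition \ref{Pmain}, and $j\in\{0,1\}$. Since $\ga\ge t^{-1-\sigma}$,
\begin{equation}\label{D01}
\D_0\ls t^{(1+\sigma)/2}\D_1.
\end{equation}

\subsection{Radial coefficients}
Let $l\ge0$. Suppose that $g$ is holomorphic and bounded by $1$ within distance $c2^l$ of the support of $\chi_l$. Then $|\widehat{\chi_lg}(\xi)|\ls2^l\exp(-c|2^l\xi|^{3/4})$, and so
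\begin{equation}\label{dyad}
\|\chi_lg\|_\A\ls1,\qquad\|\chi_lg\|_*\ls2^{l/2}.
\end{equation}
Summing over $l$, we see that $\chi v^{-a}\in\A$ for $a>0$, and that $\|\chi v^{-a}\|_*\ls1$ for $a>1/2$.

By \eqref{boot}, $\|b\|_\A+\|\pa_vb\|_\A\ls\eps_1$. Power series in $\A$ show that $Y':=\pa_vY$ and $V_y=1/Y'$ are bounded in $\A$. They also show that, for $v\ge1/2$,
\begin{equation}\label{Y}
Y=v(1+e_1),\qquad Y'/Y=(1+e_2)/v,\qquad\|e_1\|_\A+\|e_2\|_\A\ls\eps_1.
\end{equation}
In particular, for $r\in\frac12\mathbb N_0$, the function $y^{-r}$ agrees on $\{v\ge1\}$ with an element of $\A$ of norm at most $C^{r+1}$.

Finally, $B\mu\gtrsim t^{1-\sigma}e^\Lambda\br\xi^{-12}$, and $72\cdot4\sigma+\sigma<1/2$. Hence
\begin{equation}\label{Vdot}
\|\dot V\|_{e^\Lambda\br\xi^{60}}\ls t^{-3/2}\|R\|_{B\mu},\qquad[R]\ls t^{\sigma-1}\D_0,\qquad[\Pi_>R]\ls t^{-4}\D_0.
\end{equation}

\subsection{The conformal factor}
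We refer to $\alpha_1,\alpha_2,\alpha_3,\dot\alpha_2,\dot\alpha_3$ and their conjugates as \emph{parameters}, and to the subscript as the \emph{index}. The letter $E$ denotes any finite sum of terms $\beta\,a(v)e^{\pm ik\theta}$, where $\beta$ is a parameter of index $k$ and $\|a\|_\A\ls1$. The Fourier transform of $e^{ik\theta}=e^{ikz+iktv}$ is a point mass at $(k,kt)$. By Lemmas \ref{Lw}(d) and \ref{Lprod}(i),
\begin{equation}\label{E}
|E|_{\ga^{j/2}AD^2}+|tE|_{\ga^{j/2}AD^2/\br\ze}+|tE|_{\ga^{j/2}B}\ls\fa,\qquad[E]\ls\fa e^{-c\sqrt t}.
\end{equation}

The letter $\N$ denotes any function with
\[
|\N|_{e^\Lambda\br\ze^4}\ls\eps_1\fa\,e^{-c\sqrt t}.
\]
Such a function is $O(\eps_1\fa e^{-c\sqrt t})$ in all the norms in \eqref{E} and in Lemma \ref{Lu} below, because those weights are bounded by $t^Ce^\Lambda\br\ze^4$. The class is stable under multiplication by powers of $t$ and by bounded elements of $\A$.

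Consider a product $\beta_1\cdots\beta_n$ of $n\ge2$ parameters whose indices $k_1,\dots,k_n$ have sum at least $|k|$. Each factor satisfies $|\beta_l|\le\fa e^{-\Lambda(k_l,k_lt)}$. Lemma \ref{Lw}(a) therefore gives, for $r\in\frac12\mathbb N_0$ with $r\le3n$,
\begin{equation}\label{mono}
|\beta_1\cdots\beta_n\,y^{-r}e^{ik\theta}|_{e^\Lambda\br\ze^4}\le(C\fa)^n\,t^4e^{-\lambda\sqrt t/2}.
\end{equation}
Consequently, a series of such monomials whose coefficients of degree $n$ have total size at most $C^n$ is of type $\N$.

Let $G$ be a fixed analytic function of $\alpha_2w^2$, $\alpha_3w^3$ and their conjugates, equal to $1$ at the origin. Let $G_1$ be its linear part. Examples are $J$, $J^{-1}$ and $J(w/x)^k$.

\begin{lemma}\label{LG}
On $\{v\ge1\}$ we have
\begin{equation}\label{G}
G=1+G_1+y^{-2}\N,\qquad yG_1=E,\qquad yq=E+\N.
\end{equation}
Moreover, on the same set,
\begin{equation}\label{Gom}
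G\om-\br{G\om}=c_*G_1+v^{-p}g_G,\qquad\|g_G\|_{\ga^{j/2}A}\ls\|f\|_{\ga^{j/2}A}+\eps_1\D_j.
\end{equation}
\end{lemma}

\begin{proof}
Expand $G$, and also $q=\dot\alpha_2w^2(x/w)^2+\dot\alpha_3w^3(x/w)^3$, in power series. Every monomial of degree at least two contains a factor $y^{-2}$. So \eqref{G} follows from \eqref{mono}. In particular,
\begin{equation}\label{G-1}
|v(G-1)|_{\ga^{j/2}Bt}+|G-1|_{\ga^{j/2}Bt}\ls\fa,\qquad[G-1]\ls\fa e^{-c\sqrt t}.
\end{equation}
Since $\om=\om^\flat+v^{-p}f$, we may take for $g_G$ the non-zero modes of
\[
Gf+\chi v^{p-1}(\om^\flat-c_*)\cdot v(G-1)+c_*\chi v^py^{-2}\N.
\]
Apply Lemma \ref{Lprod}(iii) to $(G-1)f$. Apply Lemma \ref{Lprod}(i) to the other two terms, using \eqref{flat} and $2-p>1/2$.
\end{proof}

\subsection{The velocity}
We prove the following proposition in Section \ref{S6}, using only the results above.

\begin{proposition}\label{Ph}
The function $h$ has an extension with $\br h=0$ and $|h|_{\ga^{j/2}AD^2}\ls\D_j$.
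\end{proposition}

\begin{lemma}\label{Lu}
We can write $u^z=u_1+u_2$, with $\br{u_1}=0$, so that
\begin{gather*}
|u_1|_{\ga^{j/2}AD^2/\br\ze}+|u_2|_{\ga^{j/2}B\nu}+|u^v|_{\ga^{j/2}B\mu/\ga}+|\dot y|_{\ga^{j/2}B\mu/\ga}\ls\D_j,\\
[h]+[\mathbf u]+[\dot y]\ls t^{-2}\D_0.
\end{gather*}
\end{lemma}

\begin{proof}
By Proposition \ref{Ph} and \eqref{key},
\[
|\pa_zh|_{\ga^{j/2}B\mu/\ga}+|u_0|_{\ga^{j/2}AD^2/\br\ze}\ls\D_j,\qquad|u_0|_{\ga^{j/2}B\nu}\ls t^4\D_j,\qquad[h]+[\pa_zh]+[u_0]\ls t^{-2}\D_0.
\]
By \eqref{ydot} and \eqref{G}, $\dot y=\pa_zh+E+\N+(J^{-1}-1)\pa_zh$. The term $E$ is controlled by \eqref{E} and \eqref{key}. For the product, use Lemma \ref{Lprod}(ii), \eqref{G-1} and $\mu/\ga\ls t^2$. This gives
\[
|(J^{-1}-1)\pa_zh|_{\ga^{j/2}B\mu/\ga}\ls t\fa\cdot t^{-2}\D_0+\fa e^{-c\sqrt t}\D_j\ls\D_j.
\]
The same bounds then hold for $u^v=V_y\dot y$.

By \eqref{uz} and \eqref{G}, we may take
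\[
u_1=u_0+E+tE,\qquad u_2=\Pi_>R+(J^{-1}-1)(R+u_0)+\N.
\]
The bound on $u_1$ follows from \eqref{E}. On the frequency support of $\Pi_>R$ we have $\nu=\mu$, which controls the first term of $u_2$. For the product, use $\nu\le t^{1+\sigma}$, $\nu\le t\mu$ and \eqref{Vdot}. This gives
\[
|(J^{-1}-1)(R+u_0)|_{\ga^{j/2}B\nu}\ls t^\sigma\fa\cdot t^{\sigma-1}\D_0+\fa e^{-c\sqrt t}\,t^4\D_j\ls\D_j.
\]
The bounds in the norm $[\cdot]$ follow term by term from \eqref{Vdot}, \eqref{E} and \eqref{G-1}.
\end{proof}

\subsection{The parameters}

\begin{lemma}\label{Lalpha}
We have $\fa\ls\|f\|_{\ga^{j/2}A}+\eps_1\D_j$. Consequently $\D_j\approx\|f\|_{\ga^{j/2}A}+\|R\|_{\ga^{j/2}B\mu}$.
\end{lemma}

\begin{proof}
Up to a constant factor, $\int a\,g_k\,dy=\widehat{aY'g}(k,kt)$. Since $\ga(k,kt)\approx1$, Lemma \ref{Lprod}(i) gives
\begin{equation}\label{moment}
A(k,kt)\Big|\int a\,g_k\,dy\Big|\ls\|a\|_*\|g\|_{\ga^{j/2}A},\qquad1\le|k|\le4.
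\end{equation}
Change variables in \eqref{alpha}. The discs $\{|x|<r\}$ and $\{|w|<r\}$ differ by a set of area $O(r^4)$, so the principal value is unchanged for $k\le3$. With $G=J(w/x)^k$ we get
\[
\alpha_k=-\frac1{2k}\int\chi(v/2)\,y^{k/2-2}(G\om)_k\,dy.
\]
Insert \eqref{Gom}. The term $c_*G_1$ contributes $O(\eps_1|\alpha_k|)$, and \eqref{moment} bounds the term containing $g_G$.

For $k=2,3$, the invariance of the Poisson bracket gives $2\pi k\dot\alpha_k=\int(X\cdot\nabla\om)x^{-k}\,dw$. Write $\om=\om^\flat+v^{-p}f$, and integrate by parts in the second term. Here we use that $X$ is divergence free and that $f$ has compact support. Write $w\pa_w(x^{-k})=-kw^{-k}G$, where $G$ is as in Lemma \ref{LG}. Then
\[
\dot\alpha_k=\frac12\int y^{k/2-1}v^{-p}\Big(fG\Big(\frac{iX^\theta}y-\frac{X^y}{2y^2}\Big)\Big)_kdy+\frac1{2k}\int y^{k/2-2}V_y\,\pa_v\om^\flat\,\big((w/x)^k\pa_\theta h\big)_k\,dy.
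\]
Both integrands are supported in $\{v\ge8\}$. Since $p>1$, we have $\|\chi y^{k/2-1}v^{-p}\|_*\ls1$.

Recall that $X^\theta=v+R+2h/y-\pa_yh$ and $X^y=\pa_\theta h$. By Proposition \ref{Ph} and \eqref{key}, each $g\in\{h,\pa_yh,\pa_\theta h\}$ satisfies $|g|_{\ga^{j/2}Bt}\ls\D_j$ and $t[g]\ls\D_0$. Apply Lemma \ref{Lprod}(iii) to these functions, to the radial function $R$, and to $G-1$. It shows that the expression in the outer parentheses of the first integral has $\|\cdot\|_{\ga^{j/2}A}$ norm at most $C\|f\|_{\ga^{j/2}A}+C\eps_1\D_j$. In the same way, using \eqref{flat} and Lemma \ref{Lprod}(i),
\[
\|v^p\pa_v\om^\flat\,(w/x)^k\pa_\theta h\|_{\ga^{j/2}A}\ls\eps_1\D_j.
\]
Now apply \eqref{moment} to both integrals.
\end{proof}

\section{Bootstrap estimates, I: the variables $f$, $R$, and $b$}\label{S5}

We write $(\cdot,\cdot)_W$ for the inner product associated with $\|\cdot\|_W$.

\subsection{The transport terms}

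\begin{lemma}\label{Ltr}
(i) If $W\in\{A,\,B\mu,\,B\br\xi^{40}\}$, then $|\re(\dot V\pa_vg,g)_W|\ls\eps_1\|g\|_{\ga^{1/2}W}^2$. For the last two weights we take $g=g(v)$.

(ii) We have $|\re(\mathbf u\cdot\nabla f,f)_A|\ls\eps_1\D_1^2$.
\end{lemma}

\begin{proof}
In (i) let $\mathbf w=(0,\dot V)$. In (ii) let $\mathbf w=\mathbf u$, $W=A$ and $g=f$. We must bound the real part of
\[
\iint W(\ze)^2\,\overline{\widehat g(\ze)}\;i\ze'\cdot\widehat{\mathbf w}(\eta)\,\widehat g(\ze'),\qquad\eta:=\ze-\ze'.
\]

{\bf Step 1. The region $|\eta|\le\min\{|\ze|,|\ze'|\}$.} This region is symmetric and $\mathbf w$ is real. We may therefore replace $W(\ze)^2\ze'$ by
\[
\tfrac12\big(W(\ze)^2\ze'-W(\ze')^2\ze\big)=\tfrac12W(\ze)W(\ze')\Big[\Big(\frac{W(\ze)}{W(\ze')}-1\Big)\ze'-\Big(\frac{W(\ze')}{W(\ze)}-1\Big)\ze-\eta\Big].
\]
Here $\br\ze\approx\br{\ze'}$. By Lemma \ref{Lw}(a),
\[
e^{|\Lambda(\ze)-\Lambda(\ze')|}\ls W_0(\eta)\br\eta^{-n},\qquad\br\ze\,|\Lambda(\ze)-\Lambda(\ze')|\ls\br\ze^{1/2}|\eta|\le t^{1+\sigma}\ga(\ze)|\eta|.
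\]

Write $W=e^\Lambda Q$. In case (i) we have $k=k'$. Lemma \ref{Lw}(e) gives $\br\ze|\pa_\xi\log Q|\ls t^{1+\sigma}\ga$, and $Q$ is $\xi$-tempered of order $52$. Hence
\[
\br\ze\,|Q(\ze)/Q(\ze')-1|\ls t^{1+\sigma}\ga(\ze)\br\eta^C.
\]
In case (ii), Lemma \ref{Lw}(e) gives the same bound with $t^2$ in place of $t^{1+\sigma}$. Since $\ga$ is tempered, the square bracket is bounded by
\[
C\,T_*\,\ga(\ze)^{1/2}\ga(\ze')^{1/2}W_0(\eta),
\]
where $T_*=t^{1+\sigma}$ in (i) and $T_*=t^2$ in (ii). By \eqref{Vdot} and Lemma \ref{Lu}, $T_*[\mathbf w]\ls\eps_1$ in both cases. Young's inequality gives the required bound.

{\bf Step 2. The rest of (i).} Outside the first region we have $\br{\ze'}\le2\br\eta$. Thus $W(\ze)|\ze'|\ls W(\ze')e^{\Lambda(\eta)}\br\eta^{53}$. We conclude using \eqref{Vdot} and $\ga\ge t^{-1-\sigma}$.

{\bf Step 3. The region $|\ze|<|\eta|\le|\ze'|$ in (ii).} Here $\Lambda(\ze)\le\Lambda(\ze')$ and $\br{\ze'}\le2\br\eta$. Also $Q_A$ and $1/Q_A$ grow at most polynomially. So $A(\ze)|\ze'|\ls A(\ze')W_0(\eta)$. The contribution is at most $C[\mathbf u]\|f\|_A^2\ls\eps_1t^{-2}\D_0^2\ls\eps_1\D_1^2$.

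{\bf Step 4. The region $|\ze'|<|\eta|$ in (ii).} By Lemma \ref{Lu} and Young's inequality, it suffices to show that
\begin{equation}\label{react}
\ga(\ze)^{-1/2}A(\ze)\ls\ga(\eta)^{1/2}\,\widetilde W(\eta)\,W_0(\ze')\br{\ze'}^{-1}.
\end{equation}
Here $\widetilde W=B\mu/\ga$ for $u^v$, $\widetilde W=B\nu$ for $u_2$, and $\widetilde W=AD^2/\br\cdot$ for $u_1$. The first two cases follow from $m\ls\mu$, $m\ls\ga\nu$ and \eqref{para}.

For $u_1$, write $\eta=(\ell,\xi_1)$. We have $\ell\ne0$. We also have $k\ne\ell$, because $u_1$ multiplies $\pa_zf$. By \eqref{para} and temperedness, \eqref{react} reduces to
\[
m(k,\xi_1)\br\eta\ls\ga(\eta)m(\eta)D(\eta)^2\br{\ze'}^C.
\]
If $m(k,\xi_1)=1$, this is \eqref{key}. Otherwise $\xi_1\in Z_k$, so $D(\eta)\ge|\xi_1-\ell t|\ge t/2$. The inequality then follows from the bound $\br\cdot m\ls t^2\ga$ at the point $(k,\xi_1)$, since $\ga$ is tempered.
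\end{proof}

\subsection{Proof of Proposition \ref{Pmain}}
We begin with the source terms. Let $S'$ be either $S$ or $J\om/y$. By \eqref{flat}, \eqref{G-1}, Lemma \ref{Lprod} and the bound $\ga\ls t^{-1-\sigma}\br\ze^2$,
\[
\|S'\|_B\ls\eps_1,\qquad\|S'\|_{\ga^{1/2}A}\ls\D_1+\eps_1t^{-(1+\sigma)/2}.
\]
Apply Lemma \ref{Lprod}(ii) with the weight $\ga^{-1/2}B\mu\ls t^2\ga^{1/2}B$. With Lemma \ref{Lu} and \eqref{D01}, this gives
\begin{equation}\label{src}
\|u^vS\|_{\ga^{-1/2}B\mu}+\|\dot y\,J\om/y\|_{\ga^{-1/2}B\mu}\ls\eps_1\D_1+\D_0\big(\D_1+\eps_1t^{-(1+\sigma)/2}\big)\ls\eps_1\D_1.
\end{equation}
Similarly, by \eqref{Vdot},
\[
\|\dot VS\|_{\ga^{-1/2}A}\ls t^{-3/2}\D_0\,t^{1+\sigma}\|S\|_{\ga^{1/2}A}\ls\eps_1\D_1.
\]
Recall that $A\ls B\mu$. Equation \eqref{feq}, Lemma \ref{Lw}(b) and Lemma \ref{Ltr} now give
\begin{equation}\label{Ef}
\frac d{dt}\|f\|_A^2+c\|f\|_{\ga^{1/2}A}^2\le C\eps_1\D_1^2.
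\end{equation}

For $R$ the weight contains the increasing factor $\mu$, which satisfies $\pa_t\log\mu\le1/t$. For $|\xi|\le Kt^{4\sigma}$, this growth is cancelled by the term $-t^{-1}\Pi_\le R$ in \eqref{Req}. For $|\xi|>Kt^{4\sigma}$ we have $1/t\le K^{-1/2}\ga$. We fix $K$ so large that this is absorbed by Lemma \ref{Lw}(b). Lemma \ref{Ltr}(i) and \eqref{src} then give
\begin{equation}\label{ER}
\frac d{dt}\|R\|_{B\mu}^2+c\|R\|_{\ga^{1/2}B\mu}^2\le C\eps_1\D_1^2.
\end{equation}
Add \eqref{Ef} and \eqref{ER}, and use Lemma \ref{Lalpha} with $j=1$. For small $\eps_1$ we obtain $\frac d{dt}\E\le0$. Lemma \ref{Lalpha} with $j=0$ then gives $\D_0\ls\E(1)^{1/2}$.

In \eqref{beq}, the transport term is absorbed by Lemmas \ref{Lw}(b) and \ref{Ltr}(i). By \eqref{Vdot},
\[
\|b(t)\|_{B\br\xi^{40}}\ls\int_1^t\tau^{-3/2}\E(\tau)^{1/2}\,d\tau\ls\E(1)^{1/2}.
\]
The remaining bounds in \eqref{concl} follow from Lemma \ref{Lu} and \eqref{Vdot}.\qed

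\section{Bootstrap estimates, II: the stream function}\label{S6}

In this section we prove Proposition \ref{Ph}. For $k\ne0$ let $a_\pm:=2\pm|k|/2$, and put
\[
T^+_ag(y):=\int_y^\infty\Big(\frac y{y'}\Big)^ag(y')\,dy',\qquad T^-_ag(y):=\int_0^y\Big(\frac y{y'}\Big)^ag(y')\,dy'.
\]
Let $\K$ act on the $k$-th mode by
\[
\K_k:=-\frac{T^+_{a_+}+T^-_{a_-}}{2|k|}\quad(|k|\ge5),\qquad\K_k:=-\frac{T^+_{a_+}-T^+_{a_-}}{2|k|}\quad(1\le|k|\le4).
\]
Then $(2y^2)^{-1}\K_k$ is a right inverse of $\Delta_w$ on this mode. For $|k|\ge5$ it is the Newtonian potential. Note that $T_a^+$ occurs only with $a\ge0$, and $T_a^-$ only with $a\le-1/2$. In all cases $1+|a|\approx|k|$.

\begin{lemma}\label{Lgreen}
Let $W=\ga^{j/2}A$ and $\chi^\sharp:=\chi(v/2)$. If $\br g=0$, then
\[
|\chi^\sharp\K(\chi^\sharp v^{-p}g)|_{D^2W}\ls\|g\|_W.
\]
\end{lemma}

\begin{proof}
Let $T$ be the operator that acts on each mode by the first of the two operators $T^\pm_a$ in $\K_k$, or the one that acts by the second. We claim that
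\begin{equation}\label{Tbound}
|\chi^\sharp T(\chi^\sharp v^{-p}g)|_{DW}\ls\|g\|_W.
\end{equation}
The proof also applies with $\pa_v\chi^\sharp$ as the outer cutoff.

The claim implies the lemma. Indeed, $\pa_yT_a^\pm g=(a/y)T_a^\pm g\mp g$, and the terms $\mp g$ cancel in $\pa_y\K_k$. So both $|k|\K_k$ and $y\pa_y\K_k$ are combinations of the operators $T$ with bounded coefficients. Since $\pa_v-t\pa_z=Y'\pa_y$, this supplies the second factor of $D$.

To prove \eqref{Tbound}, write $\chi^\sharp=\sum_{l\ge1}\chi_l$ and consider $\chi_lT(\chi_{l'}v^{-p}g)$. Let $G(v)$ be the $k$-th Fourier coefficient of $Y'g$ in $z$.

{\bf Step 1. The case $|l-l'|\le4$.} The $k$-th coefficient in $z$ of this term is
\[
\int_0^\infty\Theta(v,s)\,G(v\pm s)\,e^{\mp ikts}\,ds.
\]
By \eqref{Y}, the kernel is
\[
\Theta(v,s)=\chi_l(v)\,\frac{\chi_{l'}(v\pm s)}{(v\pm s)^p}\,\exp\Big(-|a|s\int_0^1\frac{1+e_2(v\pm\rho s)}{v\pm\rho s}\,d\rho\Big).
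\]
It vanishes unless $s\ls2^l$.

First omit $e_2$. The exponential is then holomorphic in $v$ within distance $c2^l$ of the support of $\Theta(\cdot,s)$, and it is bounded there by $\exp(-c|a|s2^{-l})$. So the argument for \eqref{dyad} applies. Next, on the relevant range $e_2(v)/v$ agrees with an element of $\A$ of norm $O(\eps_12^{-l})$. Its contribution is therefore a factor of norm $O(\exp(C\eps_1|a|s2^{-l}))$ in $\A$. The derivative $\pa_s\Theta$ is treated in the same way. We obtain
\[
\|\Theta(\cdot,s)\|_\A+2^l|k|^{-1}\|\pa_s\Theta(\cdot,s)\|_\A\ls2^{-pl}\exp(-c|k|s2^{-l}).
\]

The Fourier transform of our term is a constant multiple of
\[
\int\widehat G(\xi')\int_0^\infty\widehat\Theta(\xi-\xi',s)\,e^{\pm i(\xi'-kt)s}\,ds\,d\xi'.
\]
Estimate the inner integral both directly and after one integration by parts in $s$. It is at most $C\,\Theta^*(\xi-\xi')/D(k,\xi')$, where
\[
\Theta^*:=|\widehat\Theta(\cdot,0)|+\int_0^\infty\big(|k||\widehat\Theta|+|\pa_s\widehat\Theta|\big)\,ds,\qquad\int e^\Lambda\br\xi^{20}\Theta^*\,d\xi\ls2^{(1-p)l}.
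\]
The weight $DW$ is admissible. By Young's inequality, and after summing the squares over $k$, this term has $\|\cdot\|_{DW}$ norm at most $C2^{(1-p)l}\|g\|_W$. This is summable in $l$ because $p>1$.

{\bf Step 2. The case $|l-l'|\ge5$.} The term vanishes unless $l<l'$ for $T^+$, or $l>l'$ for $T^-$. In those cases the $k$-th mode is a constant multiple of
\[
2^{-|a||l-l'|}\;\chi_l\,(2^{-l}Y)^ae^{ik\theta}\;\int\chi_{l'}v^{-p}(2^{-l'}Y)^{-a}G(v)e^{-iktv}\,dv.
\]
By \eqref{dyad} and \eqref{Y},
\[
\|\chi_l(2^{-l}Y)^a\|_\A\ls3^{|a|},\qquad\|\chi_{l'}v^{-p}(2^{-l'}Y)^{-a}\|_*\ls3^{|a|}2^{(1/2-p)l'}.
\]
Use the last inequality of Lemma \ref{Lprod}(i) for the integral. Since $D(k,kt)\approx|k|$, the $|\cdot|_{DW}$ norm of this mode is at most
\[
C|k|\,9^{|a|}2^{-|a||l-l'|}2^{-3l'/4}\|g\|_W\le C|k|\,2^{-|a||l-l'|/4}2^{-3l'/4}\|g\|_W.
\]
For $|k|\ge5$ we have $|a|\ge|k|/10$, so this is summable over $k,l,l'$. For $|k|\le4$ only $l<l'$ occurs, and $\sum l'2^{-3l'/4}<\infty$. This proves \eqref{Tbound}.
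\end{proof}

\begin{proof}[Proof of Proposition \ref{Ph}]
We have $\Psi=\frac1{2\pi}\log|\cdot|*(J\om)+\re\mathcal Q$, where the convolution is in $w$ and
\[
\mathcal Q(w):=\frac1{2\pi}\int\log\frac{x(w)-x(w')}{w-w'}\,(J\om)(w')\,dw'-\sum_{n=1}^3\alpha_n\,x(w)^n.
\]
The logarithm is holomorphic in $(w,w',\alpha_2,\alpha_3)$ for $|w|,|w'|\le2$ and small $\alpha_2,\alpha_3$. It is invariant under
\[
(w,w',\alpha_2,\alpha_3)\mapsto(\rho w,\rho w',\rho^{-2}\alpha_2,\rho^{-3}\alpha_3).
\]
Hence each monomial containing $w^k$ carries parameters whose indices have sum at least $k$. The same is true of $\alpha_nx(w)^n$. If $k\ge4$, there are then at least two parameters. Since $\int|w'|^n|J\om|\,dw'\ls\eps_1$ for all $n\ge0$, \eqref{mono} shows that the modes $|k|\ge4$ of $y^2\re\mathcal Q$ sum to a term of type $\N$.

For $|k|\ge5$, the Newtonian potential contributes $\K_k(J\om)_k$ to $h_k$. For $|k|=4$ it contributes $\K_k(J\om)_k-\frac18\int(J\om)_k\,dy$.

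For $1\le|k|\le3$ we have $h_k=\K_k(J\om)_k$ exactly. Indeed, the difference divided by $2y^2$ is the $k$-th mode of a harmonic function. It is $o(|w|^{|k|})$ at the origin, because $\Psi-\br\Psi=O(|w|^4)$ and $(J\om)_k=c_*J_k=O(|w|^{|k|})$ there. So it vanishes. This is the purpose of the conformal map.

Now insert \eqref{Gom} with $G=J$. The linear part $G_1$ of $J$ contains only the modes $|k|=2,3$. For these modes
\[
T_a^+\big(y^{-|k|/2}\big)=\frac{y^{1-|k|/2}}{a+|k|/2-1},\qquad a=a_\pm,
\]
so $\K(c_*G_1)=E$. For $|k|\le4$, the values of $\K_k$ on $I$ depend only on the source on $I$. For $|k|\ge4$ we have $(J\om)_k=\chi^\sharp v^{-p}(g_J)_k$ everywhere. Therefore, on $\T\times I$,
\[
h=\chi^\sharp\K(\chi^\sharp v^{-p}g_J)-\frac18\sum_{k=\pm4}e^{ik\theta}\int\chi^\sharp v^{-p}(g_J)_k\,dy+E+\N.
\]
We use the right side as the extension; it has no zero mode. Lemma \ref{Lgreen} bounds the first term. The last inequality of Lemma \ref{Lprod}(i) bounds the second, and \eqref{E} bounds the third. The proposition follows from \eqref{Gom}.
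\end{proof}

\section{The time-dependent weights: proof of Lemma \ref{Lw}}\label{S7}

On $Z_\ell$ we have $|\ell|<\delta t/2$ and $|\xi-\ell t|<t/2$. Put $\rho_\ell:=2|\ell|/(\delta t)\in(0,1)$. Since $d_\ell=2|\ell|\delta^{-1}(1+\tau_\ell^2)^{1/2}$, on $Z_\ell$ we have
\begin{equation}\label{basic}
\begin{gathered}
|\arsinh\tau_\ell|\le\log(2/\rho_\ell)\le\log t,\qquad\pa_t\arsinh\tau_\ell=2|\ell|/d_\ell,\qquad|\pa_\xi\arsinh\tau_\ell|=2/d_\ell,\\
|\pa_td_\ell|\le2|\ell|,\qquad|\pa_\xi d_\ell|\le2,\qquad\rho_\ell\le4\min\{1,\br\ze/(\delta t^2)\}.
\end{gathered}
\end{equation}
Let $\mathcal Z$ be the set of $\ze$ with $|k|<t$ and $\xi\in Z_\ell$ for some $\ell$. Outside $\mathcal Z$ we have $\fs=0$ and $m=1$. On $\mathcal Z$ we have $\br\ze\approx|\ell|t\ls t^2$.

\subsection{Proof of (a)}
The integrand in $\Lambda$ is increasing and concave in $\br\ze$, and its integral is at most $3(\br\ze/\delta)^{1/2}$. This gives the size of $\Lambda$. Also $\Lambda-\lambda\br\ze^{1/2}$ is a nonnegative, increasing, concave function of $\br\ze\in[0,\infty)$, and hence subadditive. For the remaining part, use $\sqrt{a+a'}\le\sqrt a+\frac12\sqrt{a'}$ for $a'\le a$.

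\subsection{Proof of (b)}
On $\mathcal Z$, \eqref{basic} gives
\[
-\pa_t\fs\ge2\Gamma-\frac{|\ell|}t\big(2+4\log(2/\rho_\ell)\big)\ge2\Gamma-C_0\delta\min\{1,\br\ze/(\delta t^2)\}^{3/4},
\]
where $C_0$ is absolute. Where $m>1$ we have $k=\ell$ and $\varphi\ge3/4$, so $|\pa_t\log m|\le3|k|/d_k\le4\Gamma$. Choose $C_1:=3C_0+1$. Then both $-\pa_t\log A$ and $-\pa_t\log B$ are at least
\[
\lambda\sigma t^{-1-\sigma}\br\ze^{1/2}+\delta\min\{1,\br\ze/(\delta t^2)\}^{3/4}+2\Gamma\gtrsim\ga.
\]

\subsection{Proof of (c)}
Let $r:=|\ze-\ze'|$. If $r\ge\sqrt t$, then $|\fs(\ze)-\fs(\ze')|\le2\log t\le4\log r$.

Suppose that $r\le\sqrt t$. At most two values of $\ell$ contribute. For each of them, the cutoff $\varphi\,(1-d_\ell/t)_+$ changes by at most $3r/t$, and $\arsinh\tau_\ell$ changes by at most $2\log(1+r)$. By \eqref{basic},
\[
|\fs(\ze)-\fs(\ze')|\le4\log(1+r)+C.
\]
Thus $e^{3\fs}$ is tempered of order $12$.

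We have $d_\ell(\xi')\le(1+r)d_\ell(\xi)$, which proves the claim for $m$. For $\xi\in Z_\ell$ it also gives
\[
\Gamma(\ze)\ls(1+r)\big(\Gamma(\ze')+|\ell|/t\big),\qquad|\ell|/t\ls\min\{1,\br\ze/t^2\}.
\]
Here we used $\varphi(k)\le\varphi(k')+r/t$, and that $d_\ell(\xi')\ge t$ if $\xi'\notin Z_\ell$. This proves the claim for $\ga$. The claims for $\mu$, $\nu$ and $D$ are immediate.

\subsection{Proof of (d)}
The bounds on $\ga$ hold because $\Gamma\le1$, and $\Gamma=0$ unless $\br\ze\ge t/2$. The bounds $\mu\le t$, $\mu\ls t^2\ga$ and $\nu\le t^{1+\sigma}$ follow from the definitions, as does $\ga\nu\ge1$.

If $m>1$, then $\br\ze\approx|k|t$, $\mu\approx t$ and $\ga\gtrsim|k|/d_k$. So $m\ls\mu$, $m\ls\ga\nu$ and $\br\ze m\ls t^2\ga$. The statements at $\ze=(k,kt)$ hold because $\tau_k=0$ and $d_k=2|k|/\delta$ there.

Let $k\ne0$. Then $d_k\approx D$, and the first three inequalities in \eqref{key} are elementary. For the last one we consider two cases.

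Suppose first that $|\xi-kt|\le|k|t/2$. Then $\br\ze\approx|k|t\approx|k|\mu$. If $\xi\in Z_k$, then $\ga mD^2\gtrsim(|k|/D)(t/D)D^2=|k|t$. If $\xi\notin Z_k$, then $D\gtrsim t+|k|$ and $\ga\gtrsim\min\{1,|k|/t\}$, so again $\ga D^2\gtrsim|k|t$.

Suppose next that $|\xi-kt|\ge|k|t/2$. Then $D\gtrsim|k|t+\br\ze$. Hence
\[
\ga D^2\gtrsim t^{-1-\sigma}\br\ze^{1/2}\big(t^{3/2}\br\ze^{1/2}+k^2t^2\big)\gtrsim\br\ze+|k|\mu.
\]

\subsection{Proof of (e)}
On $\mathcal Z$, \eqref{basic} gives
\[
|\pa_\xi\fs|+|\pa_\xi\log m|\ls|\ell|^{-1}\Big(\Gamma+\frac{|\ell|}t\log\frac2{\rho_\ell}\Big)\ls\frac\ga{|\ell|}\approx\frac{t\ga}{\br\ze}.
\]
This is the first bound.

For the second bound we may assume that $\ze$ or $\ze'$ lies in $\mathcal Z$. By (c),
\[
|Q_A(\ze)/Q_A(\ze')-1|\ls m(\ze)\br{\ze-\ze'}^{12}.
\]
On $\mathcal Z$ we have $\br\cdot m\ls t^2\ga$. This follows from (d) where $m>1$, and from the second term of $\ga$ where $m=1$. If $\ze\in\mathcal Z$, the proof is finished. Otherwise $m(\ze)=1$ and $\ze'\in\mathcal Z$, so
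\[
\br\ze\le\br{\ze'}\br{\ze-\ze'}\ls t^2\ga(\ze)\br{\ze-\ze'}^3.
\]
This completes the proof of Lemma \ref{Lw}.\qed

\end{document}
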